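\documentclass{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ol}{\overline}
\newcommand{\tm}{\tilde{m}}

\numberwithin{equation}{section}

\begin{document}

\title[Soliton resolution for the Bogoyavlensky lattices]{Soliton resolution for the Bogoyavlensky lattices with finite energy initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Bogoyavlensky lattice, soliton resolution, reflectionless sequences}
\subjclass[2020]{Primary 37K40, 37K60; Secondary 37K15, 39A06}

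\begin{abstract}
We prove that every positive finite energy solution of a Bogoyavlensky lattice of any order is, for large times, uniformly close to a superposition of solitons, whose number need not stay bounded. Although the underlying spectral problem is not self-adjoint, it gives rise to a family of Herglotz--Nevanlinna functions, which we use to show that all limit profiles are reflectionless.
\end{abstract}

\maketitle

\section{Introduction}

This article deals with the behavior for large times of the Bogoyavlensky lattice
\begin{align}\label{eqnBL}
 \dot u_n = u_n \sum_{i=1}^p (u_{n+i}-u_{n-i}), \qquad n\in\Z,
\end{align}
where the order $p$ is an arbitrary positive integer. This system of Lotka--Volterra type goes back to Narita~\cite{na82}, Itoh~\cite{it87} and Bogoyavlensky~\cite{bo88} and is one of the basic integrable discretizations of the Korteweg--de Vries equation. We consider positive solutions on a constant background, scaled to be one, for which the energy
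\begin{align}
 E(u) = \sum_{n\in\Z} (u_n-1-\log u_n)
\end{align}
is finite. Equivalently, the sequence $u-1$ is square summable. Among these solutions are the solitons $u_n(t)=1+Q_\kappa(n+c(\kappa)t-X)$ with $\kappa>0$ and $X\in\R$, where
\begin{align}\label{eqnSol}
 Q_\kappa(x) & = \frac{\cosh((p+\frac12)\kappa)-\cosh(\frac12\kappa)}{\cosh(\kappa x)+\cosh(\frac12\kappa)}, & c(\kappa) & = \frac{2}{\kappa}\sum_{i=1}^p \sinh(i\kappa).
\end{align}
Both the height $Q_\kappa(0)$ and the speed $c(\kappa)$ increase strictly with $\kappa$. The soliton resolution conjecture predicts that every solution eventually consists of such waves and a remainder that disperses.

For $p=1$, one has the Volterra lattice, which is related to the Toda lattice and has a self-adjoint Lax operator. Long-time asymptotics for the Toda lattice were derived by Kamvissis~\cite{ka93} and by Kr\"uger and Teschl~\cite{krte09} with the method of Deift and Zhou~\cite{dezh93}. Recently, Lin, Yan and Zhang~\cite{liyazh26} reduced the decay required for such results to three finite moments. Much less is known for $p\geq2$, where the Lax operator has order $p+1$ and is not self-adjoint. Besides multi-soliton solutions, there is an inverse spectral method for the semi-infinite lattice (see~\cite{os23} and the references there), for which Adler~\cite{ad22} solved the step problem explicitly. We are not aware of a result on the long-time behavior of general solutions on $\Z$, even when $u(0)-1$ has finite support. For other equations with Lax operators of higher order, the Deift--Zhou method is typically applied to rapidly decaying data under genericity assumptions, as in~\cite{chlewa23}.

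In Section~\ref{secSR}, we will prove soliton resolution for all orders $p$ and all initial data of finite energy, without any spectral assumptions. More precisely, one has
\begin{align}\label{eqnMain}
 u_n(t) = 1+\sum_{s=1}^{J(t)} Q_{\kappa_s}(n-X_s(t)) + o(1)
\end{align}
uniformly in $n\in\Z$ as $t\to\infty$. Here the $\kappa_s$ are determined by the eigenvalues of the initial data, $J(t)$ tends to their (finite or infinite) number, and $X_s(t)/t\to-c(\kappa_s)$. We obtain neither a rate of convergence nor phase shifts.

The usual Riemann--Hilbert problem is not available for square summable perturbations, so we argue by compactness. In Section~\ref{secWS}, we show that solutions of the kind used in~\cite{bedeto88} give rise to Herglotz--Nevanlinna functions. This relies on a complex variant of the zero number from oscillation theory~\cite{mpsm90}; related positivity properties of the half-line problem appear in~\cite{apkasa09,delo13}. A sum rule in the style of~\cite{deki99,kisi03} then yields a Szeg\H{o} condition in Section~\ref{secSC}. Reflectionless sequences with at most one eigenvalue are identified in Section~\ref{secRS}. The main step is Section~\ref{secLP}, where we prove that all limit profiles of a solution are reflectionless. For the shift acting on Jacobi matrices, the corresponding statement is a theorem of Remling~\cite{re11}, but our proof is different and uses Hardy spaces together with the sign of the phase, which also underlies~\cite{dezh93}. The technique of deducing uniform asymptotics from subsequential limits that are determined by a single coupling condition is taken from Eckhardt and Teschl~\cite{ecte16} and Eckhardt~\cite{ec23}. The latter article treats reflectionless integrable initial data for the Korteweg--de Vries equation.

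\section{Weyl solutions}\label{secWS}

Let $\cU$ be the set of positive sequences on $\Z$ with finite energy. We fix an arbitrary bound $E_0$ and write $K=\{u\in\cU\,|\,E(u)\leq E_0\}$. This set is shift invariant and compact in the topology of pointwise convergence. On $K$, the numbers $u_n$, $1/u_n$ and $\|u-1\|_{\ell^2}$ are uniformly bounded. Constants are allowed to depend on $K$.

The spectral problem associated with~\eqref{eqnBL} is the difference equation
\begin{align}\label{eqnDE}
 y_{n+1} = y_n + \lambda u_n y_{n-p}, \qquad n\in\Z.
\end{align}
In terms of the \emph{windows} $Y_n=(y_{n-p},\ldots,y_n)$, it takes the form $Y_{n+1}=A_nY_n$, where the matrix $A_n$ is invertible for $\lambda\neq0$. When $u=1$, we write $A$ for this matrix. Its eigenvalues are the roots of
\begin{align}
 \Lambda(z) := z^p(z-1) = \lambda,
\end{align}
which we order such that $|z_0|\geq\dots\geq|z_p|$. For real $\lambda$, they are understood as limits from the upper half-plane $\C_+$. We set $z_\ast=p/(p+1)$ and $\lambda_\ast=\Lambda(z_\ast)<0$, and for $k=1,\ldots,p$ we define
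\begin{align}
 G & = (\lambda_\ast,0), & \Gamma_k & = (-1)^k[0,\infty), & \Sigma_k & = \Gamma_k\setminus[\lambda_\ast,0].
\end{align}
With arguments taken in $[-\pi,\pi]$, we also put $V(z)=p|\arg z|+|\arg(z-1)|$.

\begin{lemma}\label{lemRoots}
For $\lambda\in\C_+$, the roots have distinct moduli and satisfy $(-1)^j\im z_j>0$ as well as $j\pi<V(z_j)<(j+1)\pi$. For real $\lambda\neq0$, one has $|z_{k-1}|>|z_k|$ if $\lambda\notin\Gamma_k$, $z_k=\ol{z_{k-1}}\notin\R$ if $\lambda\in\Sigma_k$, and $0<z_1<z_\ast<z_0<1$ if $\lambda\in G$.
\end{lemma}

\begin{proof}
On circles about zero, $|\Lambda(z)|$ increases strictly with $|\arg z|$, so that roots of equal modulus are equal or conjugate. Multiple roots only occur for $\lambda\in\{0,\lambda_\ast\}$, and $\arg\Lambda(z)\equiv\pm V(z)$ modulo $2\pi$ when $\pm\im z\geq0$. For $\lambda\in\C_+$, the roots are therefore non-real with distinct moduli and $V(z_j)\notin\pi\Z$. By continuity, it suffices to check the remaining inequalities for large $\lambda\in\I\R_+$. The roots are then asymptotic to the $(p+1)$-th roots of $\lambda$. They are ordered by increasing $|\arg z|$, because $|\Lambda(z)|$ increases with $|z|$ for $|z|>1$. Hence $(p+1)\arg z_j$ is close to $(-1)^j(j+\frac12)\pi$, as required.

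For real $\lambda\neq0$, it follows that $V(z_j)$ is the one among $j\pi$ and $(j+1)\pi$ whose cosine has the sign of $\lambda$. Thus $V(z_{k-1})=V(z_k)$ exactly if $\lambda\in\Gamma_k$, and the common value is $k\pi$. It remains to note that $V(\bar z)=V(z)$ and that $V$ equals $0$, $\pi$ and $(p+1)\pi$ on $(1,\infty)$, $(0,1)$ and $(-\infty,0)$, respectively, with $\Lambda$ mapping $(0,1)$ onto $[\lambda_\ast,0)$.
\end{proof}

Since $u_n\to1$ as $|n|\to\infty$, the Poincar\'e--Perron theory and the roughness of exponential dichotomies apply (see~\cite[Chapter~8]{el05} and~\cite{bolu15}). Suppose that $\lambda\neq0$ and $|z_{l-1}|>\rho>|z_l|$. Let $U_l$ and $S_l$ be the spaces of solutions of~\eqref{eqnDE} that are $O(\rho^n)$ as $n\to-\infty$ and as $n\to+\infty$, respectively. They have dimensions $l$ and $p+1-l$, do not depend on $\rho$, are holomorphic in $\lambda$ and are real for real $\lambda$. As $n\to-\infty$, the space of $n$-th windows of $U_l$ converges to the corresponding space for $u=1$. For non-real $\lambda$, the quotients $y_{n+1}/y_n$ of every nontrivial solution converge to roots as $n\to\pm\infty$. We let $U_0=S_{p+1}=\{0\}$ and let $U_{p+1}=S_0$ be the space of all solutions.

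\begin{theorem}\label{thmWeyl}
Let $u\in K$ and $\lambda\in\C\setminus\R$. Then $U_l\cap S_l=\{0\}$ for all $l$, and for $j=0,\ldots,p$ the space $U_{j+1}\cap S_j$ is spanned by a solution $y^j$ without zeros. The quotients $r^j_n=y^j_{n+1}/y^j_n$ lie in the same open half-plane as $z_j$ and satisfy
\begin{align}\label{eqnArg}
 |\arg(r_n^j-1)| + \sum_{i=1}^p |\arg r^j_{n-i}| = V(z_j).
\end{align}
They are holomorphic in $\lambda$ and continuous in $u\in K$, locally uniformly in $\lambda$.
\end{theorem}

\begin{proof}
Write $\angle(a,b)=|\arg(b/a)|$. For a window without zero entries, define
\begin{align*}
 V(Y_n) = \sum_{i=n-p}^{n-1}\angle(y_i,y_{i+1}) + \angle(y_n,\lambda y_{n-p}).
\end{align*}
This is the sum of the absolute arguments of $p+1$ ratios with product $\lambda$, the last of which equals $(y_{n+1}/y_n-1)/u_n$. As $y_{n+1}$ is a positive combination of $y_n$ and $\lambda y_{n-p}$, it splits the angle between them when it is not zero. Therefore
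\begin{align*}
 V(Y_n)-V(Y_{n+1}) = \angle(y_{n+1},\lambda y_{n-p}) + \angle(y_{n-p},y_{n-p+1}) - \angle(y_{n+1},\lambda y_{n-p+1}),
\end{align*}
which is non-negative by the triangle inequality. Solutions without zeros in a given finite range are dense, so $V(Y_{n'})\leq V(Y_n)$ for $n'>n$ whenever both sides are defined. If the quotients of $y$ tend to $z_a$ at $-\infty$ and to $z_b$ at $+\infty$, we obtain $V(z_b)\leq V(z_a)$ and hence $b\leq a$. This gives $U_l\cap S_l=\{0\}$. By counting dimensions, $U_{j+1}\cap S_j$ is a line, holomorphic in $\lambda$, and its nontrivial elements are precisely the solutions with $a=b=j$.

Call a window oriented if its $p+1$ ratios lie in one open half-plane. On oriented windows, $V$ is congruent to $\pm\arg\lambda$ and thus locally constant. For large $L$, the windows $Y_{\pm L}$ of all solutions in some neighborhood of $y^j$ are oriented with $V=V(z_j)$. Consider the open dense part of this neighborhood where all ratios of the windows in between are defined and non-real. There one has $V(Y_n)=V(z_j)$ for $|n|\leq L$. Each such $Y_n$ is oriented, since otherwise one could change $V(Y_n)$ by slightly rotating two ratios from opposite half-planes in opposite directions. Consecutive windows have the same orientation, because $y_{n+1}/y_n$ lies in the same half-plane as the last ratio of $Y_n$. It follows that $\im z_j\cdot\im(y_{n+1}\ol{y_n})\geq0$ on the whole neighborhood for $|n|<L$. The inequality is strict, as $y\mapsto(y_n,y_{n+1})$ is an open map. This proves the claims about zeros and half-planes, and~\eqref{eqnArg} expresses that $V(Y_n)=V(z_j)$.

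Finally, let $u^\nu\to u$ in $K$ and normalize the corresponding solutions by $|Y^\nu_0|=1$. Any subsequential limit is a nontrivial solution for $u$ with $V(Y_n)=V(z_j)$ for large $|n|$, and hence a multiple of $y^j$. So the quotients converge for each $\lambda$, and locally uniformly by Montel's theorem.
\end{proof}

For a given $k\in\{1,\ldots,p\}$, we abbreviate
\begin{align}\label{eqnM}
 m & = r_0^{k-1}, & \tm & = r_0^k, & M & = \frac{1+m\tm}{\tm-m} = \frac{1}{\tm-m}+\frac{1}{m^{-1}-\tm^{-1}}.
\end{align}
Up to a sign, each function $f$ among $r_n^j$, $m-\tm$ and $M$ is a Herglotz--Nevanlinna function whose value at $\I$ stays in a compact subset of $\C_+$ as $u$ ranges over $K$. Consequently, $f$ is outer, has finite nonzero boundary values almost everywhere, and satisfies
\begin{align}\label{eqnHB}
 |f(\lambda)|^{\pm1} & \leq \frac{C}{\im\lambda}, & \int_I \bigl(|\im f| + \bigl|\log|f|\bigr|\bigr)\,d\lambda & \leq C,
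\end{align}
on bounded subsets of $\C_+$ and for bounded intervals $I$, uniformly for $u\in K$.

For real $\lambda$, we will use a different kind of positivity. Each $l\times l$ minor formed from $l$ windows at $n+1$ is a combination of minors at $n$ with coefficients $0$, $1$ and $(-1)^{l-1}\lambda u_n$. For $\lambda\in\R\setminus\Gamma_l$, the exterior powers thus satisfy $\wedge^lA_n\geq\min(1,u_n)\wedge^l\!A\geq0$ entrywise. The eigenvalue $\zeta_l=z_0\cdots z_{l-1}$ of $\wedge^lA$ is simple and strictly dominant by Lemma~\ref{lemRoots}. By the Perron--Frobenius theorem, it is positive and has non-negative right and left eigenvectors $v_l$ and $v_l^\ast$, which we normalize by $v_l^\ast v_l=1$. For every non-negative vector $\Psi$, we get
\begin{align}\label{eqnPF}
 v_l^\ast(\wedge^lA_n)\Psi \geq \min(1,u_n)\,\zeta_l\, v_l^\ast\Psi.
\end{align}

\begin{lemma}\label{lemGap}
For $\lambda\in[\lambda_\ast,0)$ and $n\in\Z$, the map $y\mapsto(y_n,y_{n+1})$ is injective on $U_2$. For $\lambda\in G$, the space $U_2\cap S_1$ is a line.
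\end{lemma}

\begin{proof}
This is clear for $p=1$, so let $p\geq2$. Denote by $\Psi_n$ the vector of $2\times2$ minors of the $n$-th windows of a real basis of $U_2$. For $u=1$, its entries are nonzero and of one sign, since $U_2$ is spanned by $z_0^n$ and $z_1^n$ or by $z_\ast^n$ and $nz_\ast^n$. In general, we may thus assume that $\Psi_n$ has positive entries for very negative $n$. This persists for all $n$ because $\wedge^2A_n$ is non-negative and invertible, which gives the first claim. By~\eqref{eqnPF}, one has $|\Psi_n|\geq(z_0z_1-o(1))^n$ as $n\to+\infty$. A nontrivial element of $U_2\cap S_2$ would force $|\Psi_n|\leq(z_0|z_2|+o(1))^n$, so there is none. As $S_2$ has codimension one in $S_1$, the second claim follows.
\end{proof}

In particular, $r_n^0$ and $r_n^1$ extend meromorphically across $G$ with real values. We call $\lambda\in G$ an \emph{eigenvalue} of $u$ if~\eqref{eqnDE} has a nontrivial solution that is $O(z_\ast^n)$ on all of $\Z$, that is, if $U_1=U_2\cap S_1$. By Lemma~\ref{lemGap}, this means that $r_n^0(\lambda)=r_n^1(\lambda)$ in $\R\cup\{\infty\}$ for one and then all $n$. The eigenvalues are thus precisely the poles in $G$ of the function $M$ with $k=1$. They satisfy $|\lambda|\sup_n u_n\geq|\lambda_\ast|$, as one sees from $y_n=-\lambda\sum_{i\geq n}u_iy_{i-p}$.

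The map $\lambda\mapsto\kappa=\log(z_0/z_1)$ is an increasing bijection from $G$ to $(0,\infty)$. We enumerate the eigenvalues as $\lambda_1>\lambda_2>\dots$ and their parameters as $\kappa_1>\kappa_2>\dots$. Their number is denoted by $N\in\N\cup\{0,\infty\}$, and $\kappa_s\to0$ if $N=\infty$. From $\Lambda(z_0)=\Lambda(z_1)$ one computes
\begin{align}\label{eqnKappa}
 \frac{1}{1-z_1} & = \frac{\E^{-p\kappa}}{1-z_0} = \sum_{i=0}^p\E^{-i\kappa}, & \frac{1}{1-z_0}-\frac{1}{1-z_1} & = \kappa c(\kappa).
\end{align}

\section{A Szeg\H{o} condition}\label{secSC}

We now turn to boundary values on $\Sigma_k$. The spaces $U_{k+1}$ and $S_{k-1}$ are holomorphic near $\Sigma_k$ and real on $\Sigma_k$. Their intersection is two-dimensional in $\C_+$, and hence on $\Sigma_k$ outside a discrete set. Since $m\neq\tm$ almost everywhere, the boundary values of $y^{k-1}$ and $y^k$ span this intersection for almost all $\lambda\in\Sigma_k$. In particular, they span a plane that is invariant under complex conjugation. We define
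\begin{align}\label{eqnTau}
 \tau_k = \frac{4\,|\im m|\,|\im\tm|}{|m-\tm|^2} \leq \min\biggl(1,\frac{4\,|\im m|}{|m-\tm|},\frac{4\,|\im\tm|}{|m-\tm|}\biggr).
\end{align}

\begin{theorem}\label{thmSzego}
If $u\in K$, then $\log|\im m|$, $\log|\im\tm|$ and $\log\tau_k$ are integrable over each compact interval $I\subset\Sigma_k$.
\end{theorem}

\begin{proof}
Assume first that $u-1$ has finite support. For $l=1,\ldots,p$ and $\lambda\in\C\setminus\Gamma_l$, let
\begin{align*}
 D_l = v_l^\ast\Bigl(\prod\nolimits_n \zeta_l^{-1}\wedge^l\!A_n\Bigr)v_l.
\end{align*}
Here the ordered product runs over an interval containing the support, and $v_l$, $v_l^\ast$ still denote eigenvectors for $\zeta_l$ with $v_l^\ast v_l=1$. We also put $D_0=1$ and $D_{p+1}=\prod_nu_n$. The function $D_l$ is holomorphic and algebraic, and it vanishes exactly if $U_l\cap S_l\neq\{0\}$. By Theorem~\ref{thmWeyl} and~\eqref{eqnPF}, it has no zeros and is positive on $\R\setminus\Gamma_l$. It thus has a logarithm $F_l$ that is real there, with at most logarithmic singularities at finitely many points of $\Gamma_l\cup\{\infty\}$. We choose $F_0$ and $F_{p+1}$ real. Moreover, $D_1$ extends holomorphically to $G\cup\{0\}$, and first order perturbation theory gives $D_1=1+\lambda\sum_n(u_n-1)+O(\lambda^2)$. On $G$, the boundary value of $\im F_1$ is $\pi$ times the number of zeros of $D_1$ in $(\lambda,0)$, and hence non-negative.

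Normalize $y^j$ by $y^j_n/z_j^n\to1$ as $n\to-\infty$. Taking exterior products shows that $y^j_n/z_j^n\to\alpha_j:=D_{j+1}/D_j$ as $n\to+\infty$. For almost all $\lambda\in\Sigma_k$, the boundary values $y$ and $\tilde y$ of $y^{k-1}$ and $y^k$ have the following form with $z=z_{k-1}$, where we omit the powers of all other roots:
\begin{align*}
 y_n & = z^n+\dots, & \tilde y_n & = \bar z^n+cz^n+\dots, && \text{to the left of the support},\\
 y_n & = \alpha_{k-1}z^n+b\bar z^n+\dots, & \tilde y_n & = \alpha_k\bar z^n+\dots, && \text{to the right of the support}.
\end{align*}
The solution $\tilde y-\bar y-cy$ lies in $U_{k-1}\cap S_{k-1}$ and so vanishes. Comparing coefficients on the right gives $\alpha_k=\ol{\alpha_{k-1}}(1-|c|^2)$, and inserting $\tilde y=\bar y+cy$ in the definition of $\tau_k$ gives $\tau_k=1-|c|^2$. Hence $|\alpha_k/\alpha_{k-1}|=\tau_k$.

Now consider the function
\begin{align*}
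 \Phi(\lambda) = \sum_{j=0}^p\frac{F_{j+1}(\lambda)-F_j(\lambda)}{z_j(\lambda)-1}, \qquad \lambda\in\C_+.
\end{align*}
It tends to zero at infinity. As $\lambda\to0$, one has $z_0=1+\lambda+O(\lambda^2)$ and $z_j=O(|\lambda|^{1/p})$ for $j\geq1$, so that $\Phi$ tends to $\sum_n(u_n-1)-F_{p+1}=E(u)$. Both limits are attained at a power rate, and Cauchy's theorem yields
\begin{align}\label{eqnSum}
 \int_\R\frac{\im\Phi(\lambda)}{\lambda}\,d\lambda = \pi E(u).
\end{align}
For real $\lambda\neq0$, group the indices into the pairs $\{k-1,k\}$ with $\lambda\in\Gamma_k$. The terms of $\Phi$ that are left over are real. For each pair, $F_{k+1}-F_{k-1}$ is real, so that its contribution to the integrand is
\begin{align*}
 \frac{|\log\tau_k|\,|\im z_k|}{|\lambda|\,|z_k-1|^2} \quad\text{on }\Sigma_k, \qquad\qquad \frac{\im F_1}{\lambda}\biggl(\frac{1}{z_0-1}-\frac{1}{z_1-1}\biggr) \quad\text{on }G.
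\end{align*}
All of these are non-negative, and thus $\int_I|\log\tau_k|\,d\lambda\leq C_IE(u)$.

For general $u$, let $u^L\in K$ agree with $u$ for $|n|\leq L$ and equal one otherwise. By~\eqref{eqnTau} and~\eqref{eqnHB}, the integrals of $\log|\im m|$ and $\log|\im\tm|$ over $I$ for $u^L$ are bounded from below, uniformly in $L$. The functional $\int_I\log\im f\,d\lambda$ is upper semicontinuous under locally uniform convergence of Herglotz--Nevanlinna functions, by the semicontinuity of the entropy~\cite[Section~5]{kisi03}. The lower bounds therefore hold for $u$ as well, and the claim follows from~\eqref{eqnHB}.
\end{proof}

\section{Reflectionless sequences}\label{secRS}

A sequence $u\in\cU$ will be called \emph{reflectionless} if $r_n^k=\ol{r_n^{k-1}}$ almost everywhere on $\Sigma_k$ for all $n\in\Z$ and $k=1,\ldots,p$. In this case, the functions $r_n^0,\ldots,r_n^p$ turn out to be branches of a single Herglotz--Nevanlinna function of $z$.

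\begin{theorem}\label{thmRefl}
Let $u\in\cU$ be reflectionless. If $u$ has no eigenvalues, then $u=1$. If $u$ has exactly one eigenvalue, with parameter $\kappa$, then $u_n=1+Q_\kappa(n-X)$ for some $X\in\R$.
\end{theorem}

\begin{proof}
Every $z\in\C_+$ with $V(z)\notin\pi\Z$ equals $z_j(\lambda)$ for the non-real number $\lambda=\Lambda(z)$ and one index $j$. We set $R_n(z)=r^j_n(\lambda)\in\C_+$. Near a point of $\C_+$ with $V(z)=k\pi$, the map $\Lambda$ is conformal and sends this level curve into $\Sigma_k$. On its two sides, $R_n$ is given by $r_n^{k-1}$ and $r_n^k$, evaluated in opposite half-planes. As $u$ is reflectionless, the boundary values agree almost everywhere. By Morera's theorem, the bounded function $(R_n-\I)/(R_n+\I)$ extends across the curve. Thus $R_n$ is a Herglotz--Nevanlinna function, and~\eqref{eqnDE} turns into
\begin{align}\label{eqnRic}
 (R_n-1)R_{n-1}\cdots R_{n-p} = u_nz^p(z-1).
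\end{align}
By~\eqref{eqnArg}, the arguments of all factors on the left tend to zero as $z$ approaches $(1,\infty)$ and to $\pi$ as $z$ approaches $(-\infty,0)$. So $R_n$ extends holomorphically to these intervals, with $R_n>1$ on the first and $R_n<0$ on the second one.

On $(z_\ast,1)$ and $(0,z_\ast)$, the function $R_n$ is given by $r_n^0$ and $r_n^1$, respectively, and hence is real and meromorphic. Write $R_n=\tan\vartheta$ on these intervals with $\vartheta$ continuous and strictly increasing. Then
\begin{align*}
 \Theta(\lambda) = \vartheta(z_0(\lambda))-\vartheta(z_1(\lambda)), \qquad \lambda\in G,
\end{align*}
is a sum of two increasing functions and lies in $\pi\Z$ exactly at the eigenvalues. Since $N\leq1$, it is bounded, and then so is $\vartheta$. The measure of $R_n$ thus has finite support, which means that $R_n$ is rational. Being increasing between its poles, it has finite values $R_n(0)\leq0$ and $R_n(1)\geq1$. Because all zeros and poles are simple, \eqref{eqnRic} now forces $R_n(0)=0$, $R_n(1)=1$ and a pole at infinity for every $n$.

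If $R_n$ has $d$ poles in $(0,1)$, we may take $\vartheta$ to be continuous on $[0,1]$, running from $0$ to $d\pi+\pi/4$. Then $\Theta$ increases from $0$ to $d\pi+\pi/4$, so that $d=N$. For $N=0$, this gives $R_n(z)=z$ and $u=1$.

For $N=1$, the function $R_n(z)/z$ has exactly one pole $\mu_n$ and one zero $\nu_n$, both in $(0,1)$. As $z\to\nu_n$, the normalized solutions with quotients $R_i(z)$ accumulate at a nontrivial $y\in U_2(\Lambda(\nu_n))$ with $y_{n+1}=0$. By Lemma~\ref{lemGap}, one has $y_{n+2}\neq0$, so that $\nu_n=\mu_{n+1}$. Therefore $R_n(z)=y_{n+1}(z)/y_n(z)$, where
\begin{align*}
 y_n(z) = z^n\frac{z-\mu_n}{1-\mu_n}.
\end{align*}
At the eigenvalue, the solutions $y(z_0)$ and $y(z_1)$ are proportional. Moreover, $\Theta=\pi$ there, which implies $z_1<\mu_n<z_0$. This coupling condition shows that $g_n=(\mu_n-z_1)/(z_0-\mu_n)$ is a positive constant times $\E^{\kappa n}$. From~\eqref{eqnKappa}, we get
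\begin{align*}
 1-\mu_n = (1-z_1)\frac{1+g_{n-p}}{1+g_n}.
\end{align*}
Letting $z\to\infty$ in~\eqref{eqnRic}, we finally arrive at
\begin{align*}
 u_n = \frac{1-\mu_{n-p}}{1-\mu_{n+1}} = \frac{(1+g_{n-2p})(1+g_{n+1})}{(1+g_{n-p})(1+g_{n-p+1})},
\end{align*}
which is of the claimed form.
\end{proof}

\section{Limit profiles}\label{secLP}

Equation~\eqref{eqnBL} is locally well-posed for $u-1\in\ell^2(\Z)$ and preserves positivity. It also preserves the energy, whose derivative is $\sum_n\sum_{i=1}^p(u_n-1)(u_{n+i}-u_{n-i})=0$. Initial data in $K$ thus give rise to a global solution in $K$, which we fix from now on. For a point $x=(n,t)\in\Z\times\R$, we set $|x|=|n|+|t|$ and denote the shifted sequence $(u_{n+i}(t))_{i\in\Z}$ by $u^x\in K$. Quantities associated with $u^x$ carry the superscript $x$, which is dropped for $x=0$.

The second half of the Lax pair is the linear equation
\begin{align}\label{eqnLax}
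 \dot y_n = \sum_{i=1}^p u_{n+p-i}(y_n-y_{n-i}).
\end{align}
Indeed, it implies that $\epsilon_n=y_{n+1}-y_n-\lambda u_ny_{n-p}$ obeys $\dot\epsilon_n=\sum_{i=1}^p(u_{n+i}\epsilon_n-u_n\epsilon_{n-i})$. Both equations are well-posed in $\ell^\infty$ spaces with arbitrary exponential weights at the two ends. Hence~\eqref{eqnLax} propagates solutions of~\eqref{eqnDE} and preserves the spaces $U_l$ and $S_l$. In particular, all $u^x$ have the same eigenvalues. Using~\eqref{eqnDE} to express the right-hand side of~\eqref{eqnLax} through one window, we see that the windows at $x$ and $x'$ are related by a matrix that is holomorphic in $\lambda\neq0$ and real for real $\lambda$. This matrix and its inverse are bounded by $\E^{C|x-x'|}$, locally uniformly in $\lambda\neq0$.

For $\lambda\in\C_+$, let $y^j(x)$ be the joint solution that extends $y^j$ and equals one at $x=0$. Both $y^j(x)$ and its reciprocal are finite sums of products of Herglotz--Nevanlinna functions and functions that are holomorphic for $\lambda\neq0$. Furthermore, \eqref{eqnHB} gives
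\begin{align}\label{eqnApriori}
 \bigl|\log|y^j(x)/y^j(x')|\bigr| \leq C\bigl(1+|x-x'|+|\log\im\lambda|\bigr)
\end{align}
on bounded subsets of $\C_+$ that stay away from zero. For $u=1$, one has $y^j(x)=z_j^n\E^{\omega_jt}$ with
\begin{align*}
 \omega_j = \sum_{i=1}^p(1-z_j^{-i}) = p+\frac1\lambda+\frac{1}{1-z_j}.
\end{align*}

\begin{lemma}\label{lemGrowth}
For fixed $\lambda\in\C_+$, the function $\eta(x)=\log|y^j(x)|-n\log|z_j|-t\re\omega_j$ satisfies $\eta(x)-\eta(x')=o(|x-x'|)$ as $|x-x'|\to\infty$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thmWeyl}, both $\eta(n+1,t)-\eta(n,t)$ and $\partial_t\eta(n,t)$ are of the form $g(u^x)$, where $g$ is continuous on $K$ and $g(1)=0$. Given $\varepsilon>0$, the $\ell^2$ bound on $K$ shows that $|g(u^x)|>\varepsilon$ for only a bounded number of sites $n$ at each time. The sum of $|g(u^x)|$ over any $L$ sites is thus at most $\varepsilon L+C_\varepsilon$. This gives $|\eta(n,t)-\eta(n',t)|\leq\varepsilon|n-n'|+C_\varepsilon$. It also shows that the average of $\eta$ over $L\geq C_\varepsilon/\varepsilon$ consecutive sites has a time derivative bounded by $2\varepsilon$. Altogether, we get $|\eta(x)-\eta(x')|\leq2\varepsilon|x-x'|+C_\varepsilon'$.
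\end{proof}

Now fix $k$ and write $y=y^{k-1}$ and $\tilde y=y^k$. The function
\begin{align*}
 \Delta(x) = y(x)\tilde y(x)\frac{m^x-\tm^x}{m-\tm}
\end{align*}
has no zeros in $\C_+$. With a holomorphic square root, we define
\begin{align*}
 \beta(x) & = \frac{y(x)}{\sqrt{\Delta(x)}}, & \tilde\beta(x) & = \frac{\tilde y(x)}{\sqrt{\Delta(x)}}, & \psi(x) & = \beta(x)\binom{1}{m^x}, & \tilde\psi(x) & = \tilde\beta(x)\binom{1}{\tm^x}.
\end{align*}
These functions satisfy
\begin{align}\label{eqnBeta}
 \beta(x)\tilde\beta(x) & = \frac{m-\tm}{m^x-\tm^x}, & \beta(x)^2 & = \frac{y(x)}{\tilde y(x)}\frac{m-\tm}{m^x-\tm^x}.
\end{align}
Hence~\eqref{eqnApriori} also holds for $\beta$, and for each $\lambda\in\C_+$ Lemma~\ref{lemGrowth} yields
\begin{align}\label{eqnPhase}
 \log|\beta(x)/\beta(x')| = h(x-x',\lambda)+o(|x-x'|),
\end{align}
where the phase $h$ is the linear function of $x=(n,t)$ given by
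\begin{align*}
 h(x,\lambda) = \frac12\re\biggl(n\log\frac{z_{k-1}}{z_k}+\frac{t}{1-z_{k-1}}-\frac{t}{1-z_k}\biggr).
\end{align*}
For $x\in\R^2\setminus\{0\}$, the expression in parentheses is not constant in $\lambda$. If $n\neq0$, this is because the non-constant algebraic function $z_{k-1}/z_k$ does not have an algebraic logarithm. If $n=0$, the expression has no zeros in $\C_+$ but vanishes at infinity.

\begin{theorem}\label{thmLimit}
If $|x_\nu|\to\infty$ and $u^{x_\nu}\to u^\infty$ pointwise, then $u^\infty$ is reflectionless.
\end{theorem}

\begin{proof}
Since the points $x_\nu$ may be shifted, it is enough to show that $\tm^\infty=\ol{m^\infty}$ almost everywhere on $\Sigma_k$. Let $I\subset\Sigma_k$ be a compact interval, $B$ the open disc with diameter $I$ and $B_+=B\cap\C_+$. Hardy spaces on half-discs are taken with respect to harmonic measure; see~\cite{du70} for the facts that we use.

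\emph{Step 1: Boundary values.} For almost all $\lambda\in I$, the plane spanned by $y$ and $\tilde y$ is invariant under conjugation. As the evolution is real, one has $\ol{y(x)}=a\tilde y(x)+by(x)$ with the coefficients
\begin{align*}
 a & = \frac{m-\ol{m}}{m-\tm}, & b & = \frac{\ol{m}-\tm}{m-\tm},
\end{align*}
which are independent of $x$ and bounded by two. Using this relation at two adjacent sites, we find $|y(x)|^2\im m^x=\Delta(x)\im m$. By Theorem~\ref{thmSzego}, it follows that $\Delta(x)>0$, so that its square root is real. Together with the analogous relation for $\tilde y$, whose coefficients $\tilde a$ and $\tilde b$ are also bounded, we obtain
\begin{align}
 \ol{\psi(x)} & = a\tilde\psi(x)+b\psi(x), & |\beta(x)|^2\im m^x & = \im m, \label{eqnScat1}\\
 \ol{\tilde\psi(x)} & = \tilde a\psi(x)+\tilde b\tilde\psi(x), & |\tilde\beta(x)|^2\im\tm^x & = \im\tm. \label{eqnScat2}
\end{align}
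In view of~\eqref{eqnBeta}, this implies $\tau_k^x=\tau_k$. Hence $\tau_k|m^x-\tm^x|\leq4|\im m^x|\leq4|m^x|$, and by~\eqref{eqnHB} and Theorem~\ref{thmSzego} we get
\begin{align}\label{eqnL1}
 \int_I\bigl|\log|\beta(x)|\bigr|\,d\lambda \leq C
\end{align}
uniformly in $x$. Taking imaginary parts in~\eqref{eqnM}, one also finds
\begin{align*}
 |\im M^x| = \frac{|\im m|\,|\tilde\psi(x)|^2+|\im\tm|\,|\psi(x)|^2}{|m-\tm|^2}.
\end{align*}
By~\eqref{eqnHB} and Theorem~\ref{thmSzego}, there is thus a weight $0<\varrho\leq1$ with $\log\varrho\in L^1(I)$ such that, uniformly in $x$,
\begin{align}\label{eqnL2}
 \int_I\bigl(|\psi(x)|^2+|\tilde\psi(x)|^2\bigr)\varrho\,d\lambda \leq C.
\end{align}

\emph{Step 2: The oscillating factor.} The functions $\beta(x_\nu)^{\pm2}$ belong to the Smirnov class of $B_+$, so that $\beta(x_\nu)$ is outer there. We factor it as $\beta(x_\nu)=O_\nu e_\nu$, where $O_\nu$ and $e_\nu$ are outer with $|O_\nu|=1$ on the semicircle and $|e_\nu|=1$ on $I$. By~\eqref{eqnL1}, the functions $\log|O_\nu|$ are locally uniformly bounded in $B_+$. After passing to a subsequence, we may assume that $O_\nu$ converges locally uniformly to a function without zeros and that $x_\nu/|x_\nu|\to\xi$.

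The functions $|x_\nu|^{-1}\log|e_\nu|$ extend harmonically to $B$ by odd reflection. They are locally uniformly bounded in $B$, due to the bound~\eqref{eqnApriori} for $\beta$ on the semicircle. By~\eqref{eqnPhase}, they converge to $h(\xi,\cdot\,)$ in $B_+$, and hence locally uniformly in $B$ along with their derivatives. The limit is odd and not identically zero, so its normal derivative has only isolated zeros in the interior of $I$. Every other interior point of $I$ is thus the center of a disc $B'\subset B$ such that
\begin{align*}
 \log|e_\nu| \leq -c|x_\nu|\im\lambda \qquad\text{or}\qquad \log|e_\nu| \geq c|x_\nu|\im\lambda
\end{align*}
on $B'_+$ for all large $\nu$, with some $c>0$. This means that either $e_\nu$ or $1/e_\nu$ is bounded by one on $B_+'$ and tends to zero there.

\emph{Step 3: Weak limits.} Consider the vector functions
\begin{align*}
 f_\nu & = \frac{\psi(x_\nu)}{e_\nu} = O_\nu\binom{1}{m^{x_\nu}}, & \tilde f_\nu & = e_\nu\tilde\psi(x_\nu) = \frac{m-\tm}{(m^{x_\nu}-\tm^{x_\nu})O_\nu}\binom{1}{\tm^{x_\nu}}.
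\end{align*}
They belong to the Smirnov class and are bounded by $C(\im\lambda)^{-3}$ on the semicircle. In $B_+$, they converge to limits $f$ and $\tilde f$, which are multiples of $(1,m^\infty)$ and $(1,\tm^\infty)$ by functions without zeros. Let $P$ be a bounded outer function on $B_+$ with $|P|^2=\varrho$ on $I$ and $|P|=(\im\lambda)^3$ on the semicircle. By~\eqref{eqnL2} and Smirnov's theorem, $Pf_\nu$ and $P\tilde f_\nu$ are bounded in $H^2(B_+)$. Their boundary values therefore converge weakly to those of $Pf$ and $P\tilde f$. On $I$, the relations~\eqref{eqnScat1} and~\eqref{eqnScat2} become
\begin{align*}
 \ol{f_\nu} & = a\tilde f_\nu+b\,e_\nu^2f_\nu, & \ol{\tilde f_\nu} & = \tilde af_\nu+\tilde b\,e_\nu^{-2}\tilde f_\nu.
\end{align*}
In the first case of Step~2, the functions $e_\nu^2Pf_\nu$ are bounded in $H^2(B_+')$ and tend to zero pointwise, so that their boundary values tend to zero weakly. We multiply the first relation by $|P|^2$ and pass to the limit to obtain $\ol{f}=a\tilde f$ almost everywhere on $B'\cap\R$. In the second case, the second relation gives $\ol{\tilde f}=\tilde af$ in the same way. As the boundary values of $f$ and $\tilde f$ are nonzero almost everywhere, either identity implies $\tm^\infty=\ol{m^\infty}$ almost everywhere on $B'\cap\R$. These intervals cover $I$ up to a countable set.
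\end{proof}

\section{Soliton resolution}\label{secSR}

It remains to find out which eigenvalues a limit profile can have, and we take $k=1$ from now on. On $G$, the measure of the Herglotz--Nevanlinna function $M^x$ consists of point masses $w_s(x)>0$ at the eigenvalues $\lambda_s$ of $u(0)$. If $u^{x_\nu}\to u^\infty$, then these measures converge vaguely. So every eigenvalue of $u^\infty$ is one of the $\lambda_s$, each sequence $w_s(x_\nu)$ converges, and
\begin{align}\label{eqnEV}
 \lambda_s\text{ is an eigenvalue of }u^\infty \quad\Longleftrightarrow\quad \lim_{\nu\to\infty}w_s(x_\nu)>0.
\end{align}
The following estimate confines each of these masses to a single trajectory.

\begin{lemma}\label{lemLoc}
For each $s$ and for $x=(n,t)$ and $x'=(n',t')$, one has
\begin{align}
 \log\bigl(w_s(x)w_s(x')\bigr) \leq -\kappa_s\bigl|n-n'+c(\kappa_s)(t-t')\bigr|+o(|x-x'|)
\end{align}
as $|x-x'|\to\infty$.
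\end{lemma}

\begin{proof}
Let $B$ be a small closed disc centered at $\lambda_s$. By Lemma~\ref{lemGap} and Theorem~\ref{thmWeyl}, the values at two adjacent sites are coordinates on $U_2$ for all $\lambda\in B$ and at all times. The matrix $T(x)$ that maps the coordinates at zero to those at $x$ is thus holomorphic and invertible on $B$ and real for real $\lambda$. Its determinant is $\Delta(x)$. Choose holomorphic coordinate vectors $\phi$ and $\tilde\phi$ without zeros for the lines $U_1$ and $U_2\cap S_1$ at $x=0$, such that $\phi(\lambda_s)=\tilde\phi(\lambda_s)\in\R^2$. We put
\begin{align*}
 \phi^x & = \Delta(x)^{-1/2}T(x)\phi, & \tilde\phi^x & = \Delta(x)^{-1/2}T(x)\tilde\phi.
\end{align*}
Then $W=\det(\phi^x,\tilde\phi^x)$ does not depend on $x$, and $M^x=(\phi^x\cdot\tilde\phi^x)/W$ with the bilinear dot product. Since the poles of $M^x$ are simple, $W$ has a simple zero at $\lambda_s$, and
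\begin{align*}
 w_s(x)w_s(x') = |W'(\lambda_s)|^{-2}\,|\phi^x(\lambda_s)|^2\,|\tilde\phi^{x'}(\lambda_s)|^2.
\end{align*}

The function $v=\log(|\phi^x||\tilde\phi^{x'}|)$ is subharmonic on $B$. In $B\cap\C_+$, one has $|\phi^x|\leq C|\psi(x)|$ and $|\tilde\phi^{x'}|\leq C|\tilde\psi(x')|$. From~\eqref{eqnHB} and~\eqref{eqnBeta}, we thus get
\begin{align*}
 v \leq \log|\beta(x)/\beta(x')|+C\bigl(1+|\log\im\lambda|\bigr),
\end{align*}
and $v$ is symmetric about the real axis if $\phi$ and $\tilde\phi$ are chosen real on it. We now average over the boundary of $B$, using~\eqref{eqnPhase} and dominated convergence with the bound~\eqref{eqnApriori} for $\beta$. Because $h(x-x',\cdot\,)$ is harmonic on $B$, this gives
\begin{align*}
 v(\lambda_s) \leq h(x-x',\lambda_s)+o(|x-x'|).
\end{align*}
By~\eqref{eqnKappa}, one has $2h(x,\lambda_s)=\kappa_s(n+c(\kappa_s)t)$. The claim follows since $x$ and $x'$ may be interchanged.
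\end{proof}

We are now ready to prove the result described in the introduction.

\begin{theorem}\label{thmMain}
Let $p\in\N$ and let $u$ be a solution of the Bogoyavlensky lattice~\eqref{eqnBL} such that $u(0)$ is positive and $u(0)-1\in\ell^2(\Z)$. Let $\kappa_1>\kappa_2>\dots$ be the parameters of the $N$ eigenvalues of $u(0)$. Then there are real functions $X_s$ with $X_s(t)/t\to-c(\kappa_s)$ as $t\to\infty$ such that
\begin{align}\label{eqnRes}
 \limsup_{t\to\infty}\,\sup_{n\in\Z}\,\Biggl|u_n(t)-1-\sum_{s=1}^JQ_{\kappa_s}(n-X_s(t))\Biggr| \leq Q_{\kappa_{J+1}}(0)
\end{align}
for every integer $0\leq J\leq N$, where the right-hand side is zero if $J=N$. In particular, the asymptotics~\eqref{eqnMain} hold with $J(t)=N$ if $N$ is finite and with some $J(t)\to\infty$ otherwise.
\end{theorem}

\begin{proof}
Let $x_\nu=(n_\nu,t_\nu)$ with $t_\nu\to\infty$ and suppose that $u^{x_\nu}\to u^\infty$. If $\lambda_s$ is an eigenvalue of $u^\infty$, then~\eqref{eqnEV} and Lemma~\ref{lemLoc} with $x'=0$ show that $n_\nu/t_\nu\to-c(\kappa_s)$. Since $c$ is injective, $u^\infty$ has at most one eigenvalue. By Theorems~\ref{thmLimit} and~\ref{thmRefl}, either $u^\infty=1$ and there is no eigenvalue, or $u^\infty=1+Q_{\kappa_s}(\,\cdot-X)$ and $\lambda_s$ is the only one.

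Next we locate the solitons. Given $s$ and $t$, let $y$ span $U_1\cap S_1$ for $u(t)$ and $\lambda=\lambda_s$. The sequence $|y_n|z_\ast^{-n}$ tends to zero at both ends and so attains its maximum at some site $n_s(t)$. The shifted solutions $y_{n_s(t)+n}/y_{n_s(t)}$ equal one at $n=0$ and are bounded by $z_\ast^n$. Hence every limit point of $u^{(n_s(t),t)}$ as $t\to\infty$ has the eigenvalue $\lambda_s$. By the first paragraph and~\eqref{eqnEV}, it follows that
\begin{align}\label{eqnCenter}
 \frac{n_s(t)}{t} & \to -c(\kappa_s), & \liminf_{t\to\infty}w_s(n_s(t),t) & > 0,
\end{align}
and that all these limit points are of the form $1+Q_{\kappa_s}(\,\cdot-X)$. They form a compact subset of $K$ that does not contain $1$, so the values of $X$ are bounded. Taking a nearest limit point in some metric on $K$, we find $X_s(t)$ such that $X_s(t)-n_s(t)$ is bounded and, for each fixed $n$,
\begin{align}\label{eqnNear}
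 u_{n_s(t)+n}(t)-1-Q_{\kappa_s}(n_s(t)+n-X_s(t)) \to 0.
\end{align}

Now suppose that~\eqref{eqnRes} fails along points $x_\nu=(n_\nu,t_\nu)$ with $t_\nu\to\infty$. We may assume that $u^{x_\nu}\to u^\infty$ and that, for each $s\leq J$, the distance $|n_\nu-n_s(t_\nu)|$ is either bounded or tends to infinity. If it is bounded for some $s\leq J$, then it tends to infinity for all other indices by~\eqref{eqnCenter}. In this case, \eqref{eqnNear} shows that the difference in~\eqref{eqnRes} tends to zero along $x_\nu$, which is a contradiction. Otherwise, the sum in~\eqref{eqnRes} tends to zero along $x_\nu$. Moreover, Lemma~\ref{lemLoc} with $x'=(n_s(t_\nu),t_\nu)$ and~\eqref{eqnCenter} give $w_s(x_\nu)\to0$ for all $s\leq J$. So $u^\infty$ is either constant one or a soliton with parameter $\kappa_s$ for some $s>J$. This yields $|u_0^\infty-1|\leq Q_{\kappa_{J+1}}(0)$ and again a contradiction.

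The last claim follows by a diagonal argument, since $Q_\kappa(0)\to0$ as $\kappa\to0$.
\end{proof}

The behavior as $t\to-\infty$ is obtained from the symmetry $(n,t)\mapsto(-n,-t)$ of~\eqref{eqnBL}. Our description of the limit profiles also rules out breathers and shows that the solitons are the only nontrivial traveling waves of finite energy.

\begin{corollary}
Let $u$ be a positive solution of~\eqref{eqnBL} with finite energy. Then $u(t)\to1$ uniformly as $t\to\infty$ if and only if $u(0)$ has no eigenvalues. If $u_{n+L}(t+T)=u_n(t)$ for some $L\in\Z$ and $T>0$ and all $n$ and $t$, then $u$ is either constant one or a soliton.
\end{corollary}

\begin{proof}
The first claim follows from~\eqref{eqnRes} with $J=0$ and from~\eqref{eqnNear}. For the second one, note that $u(0)$ is the limit of $u^{x_\nu}$ with $x_\nu=(\nu L,\nu T)$, so that the first paragraph of the previous proof applies to it.
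\end{proof}

\end{document}
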